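\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\hX}{\widehat X}
\newcommand{\hP}{\widehat P}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\no}[1]{\par\vspace{1ex}{\bf (#1)}\qquad}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par}

\begin{document}
\title{Mirror symmetry reverses\\ toric conifold transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Morrison's conjecture on the mirror of a conifold transition for all toric conifold transitions of Calabi--Yau threefold hypersurfaces, and of complete intersections whose divisors come from the ambient space. In particular, each of the $30241$ families of Batyrev and Kreuzer has a smooth projective mirror with exchanged Hodge numbers, whose periods give its Gromov--Witten invariants of genus zero. This mirror is not always the family that had been proposed. We give a deformation theoretic condition under which it is.
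\end{abstract}

\section{Introduction}

\no{1.1}
A toric variety is a {\em conifold in codimension three} if its three-dimensional cones are smooth or are cones over unit squares. Altmann and van Straten \cite{AvS} studied the deformations of these varieties, which had come up in the following approach to mirror symmetry. A general Calabi--Yau threefold $X_0$ cut out in such a variety has only nodes, and a small resolution $\hX$ has a Batyrev--Borisov mirror $Y$. Suppose that $X_0$ has a smoothing $X$. Morrison's conjecture \cite{Mo} predicts that $Y$ degenerates to a variety $Y_0$ with a crepant resolution $X^*$ mirror to $X$.

A candidate for $Y_0$ is obtained by imposing $a_1a_3=a_2a_4$ on the four coefficients of each square. It was proposed for Grassmannians and flag manifolds in \cite{Gr,Fl}, and for all small toric degenerations in \cite{Ba2}, where the comparison of Hodge numbers is posed as a problem. Batyrev and Kreuzer \cite{BK} proposed it for their $30241$ smoothable hypersurfaces. In general, neither the singular locus of $Y_0$ nor the existence of a projective $X^*$ was known. Worse, for examples with $h^{1,1}(X)=1$, Almkvist \cite{Al} and Lairez \cite{La} found Picard--Fuchs operators of order greater than four.

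We call $\hX$ {\em favourable} if $H^2(\hX,\Q)$ is spanned by toric divisors. With the conventions of (2.1), our main result is the following.

{\bf Theorem} (cf.\ (4.4), (4.5))
{\em
Assume that $\hX$ is a hypersurface or is favourable. Then the mirror family of $\hX$ contains an explicit subfamily of singular threefolds $Y_0$ with these properties.
\begin{itemize}
\item[(1)] $X_0$ has a smoothing $X$ if and only if $Y_0$ has a projective crepant resolution $X^*$.
\item[(2)] In this case $h^{1,1}(X^*)=h^{2,1}(X)$ and $h^{2,1}(X^*)=h^{1,1}(X)$.
\item[(3)] If, moreover, $\hX$ is favourable, then the normalized periods of $X^*$ are the components of Givental's $J$-function of $X$.
\end{itemize}
For a hypersurface, $Y_0$ has only nodes, and as many of them as $X_0$.
}

Complete intersections of ample divisors are favourable, so all three statements apply to the whole list of \cite{BK}. Our subfamily is given by equations
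\[
\log (a_1a_3/a_2a_4)+(\mbox{an explicit power series})=0 .
\]
The power series can be omitted if the ambient Fano variety is terminal, the defining divisors are ample, and each conifold stratum can be smoothed to first order. It can also be omitted for Grassmannians, which gives the Hodge numbers conjectured in \cite[6.1.2]{Gr}. An example shows that it cannot be omitted in general. Non-favourable complete intersections of codimension at least two are not treated here.

\no{1.2}
In \S 2 we fix the notation and match the nodes of $X_0$ with certain cones in the fan of the mirror.

In \S 3 each of these cones is given a vanishing cycle. We show that its period is the complexified volume of the corresponding exceptional curve in $\hX$. Hence the vanishing cycles satisfy the same linear relations as the curves, and they can all be shrunk at once.

The mirror theorem follows in \S 4. It needs the fact that no further singularities occur, whose proof takes up \S 5.

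Finally, \S 6 compares our family with the proposed one. This is where Minkowski decompositions and the description of $T^1$ in \cite{AvS} enter.

\no{1.3}
{\em Earlier work}: The closest result is due to Casta\~no-Bernard and Matessi \cite{CM}. In the setting of affine manifolds, they show that certain tropical $2$-cycles remove the obstructions on both sides, and they conjecture a converse. Transitions coming from nested reflexive polytopes, where the mirrors of both ends are already known, are treated in \cite{Mo,HL}.

Several ideas used below come from elsewhere. The expected position of the nodes on a hypersurface is in \cite{BK}. The degeneration in \S 5 is the one studied by Gross \cite{Gro}. Davies \cite{Da} observed that $m$ nodes can be mirror to one $\Z/m$-quotient of a node. That the mirror should become singular where the volumes of the exceptional curves vanish is a standard expectation in physics. Periods of tropical cycles are identified with canonical coordinates in \cite{RuS}. The restriction of quantum cohomology used in (4.5) follows \cite{LR,IX,LLW}.

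\section{Conifold transitions for polytopes}

\no{2.1}
Let $N,M$ be dual lattices of rank $r+3$, and let $\Delta\subseteq N_\R$ be a reflexive polytope with a {\em nef partition}. This is a system of convex functions $\varphi_1,\dots,\varphi_r\geq0$ which are linear and integral on the cones over the faces of $\Delta$ and have sum $1$ on $\partial\Delta$. We fix a projective fan $\Sigma$ which refines the face fan and whose set $V$ of primitive generators lies in $\partial\Delta$. The face fan itself is allowed. Our standing assumption is:
\begin{quote}
{\em $\Sigma$ subdivides every two-dimensional face of $\Delta$ into unimodular triangles and unit squares.}
\end{quote}
The word {\em square} will always refer to one of these cells.

Let $P$ be the toric variety of $\Sigma$, with toric divisors $D_v$. Put $V_i=\{v\in V\mid\varphi_i(v)=1\}$ and $L_i=\sum_{v\in V_i}D_v$. Let $X_0$ be the intersection of general members of the free systems $|L_1|,\dots,|L_r|$. It is pulled back from the toric variety of the face fan. So it meets only orbits of cells in the $2$-skeleton of $\Delta$, and it does so transversally. On the orbit $O_\theta$ of a square $\theta$ it has
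\[
k_\theta=L_1\cdots L_r\cdot\overline{O_\theta}
\]
nodes, and it has no other singularities. We write $\Theta=\{\theta\mid k_\theta>0\}$ and $k=\sum k_\theta$.

A projective triangulation of $\Sigma$ without new rays gives $\hP\to P$ and a small resolution $\hX\to X_0$. We assume that $\hX$ is connected with $b_1=0$. All exceptional curves over $\theta$ have the same vector $\rho_\theta\in\Z^V$ of intersection numbers with the $D_v$. Its entries are $-1$ at the ends of the chosen diagonal, $+1$ at the other two vertices of $\theta$, and $0$ elsewhere.

Classes on $\hX$ restricted from $\hP$ are called {\em ambient}. Let $h$ be the dimension of the ambient part of $H^2(\hX)$. Thus $\hX$ is favourable if $h=h^{1,1}(\hX)$. If all $L_i$ are ample on $P$, this holds by the Lefschetz theorem for class groups \cite{RS}.

Let $e$ be the dimension of the span of the $k$ exceptional curves in $H_2(\hX,\Q)$.

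{\bf Theorem:} (cf.\ \cite{Cl,Fr,Ti})
{\em
$X_0$ is smoothable if and only if each exceptional curve is a linear combination of the others in $H_2(\hX,\Q)$. A smoothing $X$ satisfies
\[
h^{1,1}(X)=h^{1,1}(\hX)-e,\qquad h^{2,1}(X)=h^{2,1}(\hX)+k-e .
\]
}

\no{2.2}
On $M_\R$ put $\psi_i(m)=-\min\langle m,V_i\cup\{0\}\rangle$. These functions form the dual nef partition of the reflexive polytope $\nabla=\{\sum\psi_i\leq1\}$. Let $\Sigma^*$ be a projective simplicial refinement of the face fan of $\nabla$ whose generators are all the non-zero lattice points of $\nabla$. Its cones of dimension at most three are smooth. For $a\in\C^V$, the equations
\[
1-\sum_{v\in V_i}a_vx^v=0\qquad(i=1,\dots,r),
\]
read as sections of the line bundles given by the $\psi_i$, define a subscheme $Y_a$ of the toric variety of $\Sigma^*$. For general $a$ it is a smooth threefold $Y$, and
\[
h^{p,q}(Y)=h^{3-p,q}(\hX)
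\]
by \cite{Ba1,BB}. Dividing the invariant volume form of the torus by the $r$ equations and taking the residue gives a holomorphic volume form $\Omega_a$. A {\em period} is a function $\int_\gamma\Omega_a$ with $\gamma$ a flat class in $H_3(Y_a,\C)$.

For $\sigma\in\Sigma^*$, let $\sigma_i$ be the set of its generators $\mu$ with $\psi_i(\mu)=1$. These sets partition the generators, and
\[
\langle\mu,v\rangle\geq-\delta_{ij}\qquad\mbox{for }\mu\in\sigma_i,\ v\in V_j .
\]
The affine chart of $\sigma$ is the quotient of $\C^{\dim\sigma}\times O_\sigma$ by a finite group $K_\sigma$ acting diagonally on the coordinates $z_\mu$. There the equations of $Y_a$ are
\[
w_i=w_i\sum_{v\in V_i}a_vx^v\,,\qquad w_i:=\prod_{\mu\in\sigma_i}z_\mu\,,
\]
with regular right hand sides. The group $K_\sigma$ preserves each $w_i$, because $\psi_i$ is integral. Each of its non-trivial elements moves at least four of the $z_\mu$, because the three-dimensional faces of $\sigma$ are smooth.

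\no{2.3}
For a square $\theta$ put $I(\theta)=\{i\mid\theta\cap V_i\neq\emptyset\}$. The $\varphi_i$ are affine on $\theta$. So either $\theta$ lies in one $V_i$, or two opposite edges of $\theta$ lie in two different parts.

{\bf Definition:}
A cone $\sigma\in\Sigma^*$ is a {\em $\theta$-cone} if $|\sigma_i|=2$ for $i\in I(\theta)$, if $|\sigma_i|=1$ for all other $i$, and if
\[
\langle\mu,v\rangle=-\delta_{ij}\qquad\mbox{for all }\mu\in\sigma_i,\ v\in\theta\cap V_j . \tag{$*$}
\]
Let $\CP$ be the set of these pairs $p=(\theta,\sigma)$, and put $m_p=|K_\sigma|$.

If $|I(\theta)|=1$, then $K_\sigma$ can move only two coordinates, so $m_p=1$. In particular this holds for hypersurfaces. If $|I(\theta)|=2$, then $K_\sigma$ acts on four coordinates by faithful characters $\chi,\chi^{-1},\chi',\chi'^{-1}$, and trivially on the others.

{\bf Lemma:}
{\em
For every square $\theta$, the sum of the $m_p$ over all $p=(\theta,\sigma)\in\CP$ equals $k_\theta$.
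}

{\bf Proof:}
For $y\in\R^r_{>0}$, the polytope of $\sum y_iL_i$ is $\{\psi_i\leq y_i\mbox{ for all }i\}$. Consider its face on which $\langle\cdot,v\rangle=-y_i$ for all $v\in\theta\cap V_i$ and all $i$. This is the polytope of the restriction to $\overline{O_\theta}$. Hence $k_\theta$ is the coefficient of $y_1\cdots y_r$ in its $r$-dimensional volume with respect to $\theta^\bot\cap M$.

The cones of $\Sigma^*$ cut the whole polytope into the products of simplices $\sum_i y_i\conv(0,\sigma_i)$. They cut the face into the products
\[
\sum_{i\in I(\theta)}y_i\conv(\sigma_i)+\sum_{j\notin I(\theta)}y_j\conv(0,\sigma_j)
\]
with $\sigma$ satisfying $(*)$. The volume of such a product is a monomial in $y$, and it is a non-zero multiple of $y_1\cdots y_r$ exactly for the $\theta$-cones. The coefficient is then the index in $\theta^\bot\cap M$ of the lattice spanned by the edges of the product at $y=(1,\dots,1)$.

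Now $M\cap\operatorname{span}\sigma$ and the sublattice spanned by the generators of $\sigma$ both map onto $\Z^{I(\theta)}$, by pairing with the sets $\theta\cap V_i$. The two kernels are the two lattices just mentioned. So the index is $|K_\sigma|$. \qed

\section{The periods of the vanishing cycles}

\no{3.1}
Let $\Lambda\subseteq\Z^V$ be the lattice of linear relations among the points of $V$, and let $\Lambda_+$ be its intersection with the Mori cone of $\hP$. Put
\[
A(\beta)=\frac{\prod_i\Gamma\big(1+\sum_{v\in V_i}\beta_v\big)}{\prod_v\Gamma(1+\beta_v)}\,,\qquad
I(a)=\sum_{\beta\in\Lambda_+}\frac{A(\beta+D)}{A(D)}\,a^{\beta+D},
\]
where $D=(D_v)_{v\in V}$. This is Givental's function with values in $H^*(\hX)$. It converges when $-\sum\log|a_v|\,D_v$ lies deep in the ample cone of $\hP$. It begins with $\Phi_0+\Phi_0\tau$, where
\[
\Phi_0=\sum_\beta A(\beta)a^\beta,\qquad
\Phi_v=\sum_\beta\frac{\partial A}{\partial\beta_v}(\beta)\,a^\beta,\qquad
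\tau=\sum_v\Big(\log a_v+\frac{\Phi_v}{\Phi_0}\Big)D_v .
\]
In $\Phi_0$ the sum may be taken over the $\beta\in\Lambda$ without negative entries. In $\Phi_v$ it may be taken over those with $\beta_w\geq0$ for all $w\neq v$. The {\em volume} of an exceptional curve over $\theta$ is
\[
\ell_\theta(a)=\log a^{\rho_\theta}+\sum_{v\in\theta}\rho_{\theta,v}\,\Phi_v/\Phi_0 .
\]
We shall use it where $a^{\rho_\theta}$ is near $1$, with the principal logarithm.

Fix $\omega\in\Z^V$ such that $\sum\omega_vD_v$ is ample on $P$ and sufficiently divisible. For each cell there is then an $m\in M$ such that $\omega_v+\langle m,v\rangle$ vanishes on the cell and is positive on the rest of $V$. For a square we call this element $m_\theta$. Applying this to the cell $\{v\}$, we see that the exponents occurring in $\Phi_0$ and $\Phi_v$ satisfy
\[
\textstyle\sum_w|\beta_w|\leq\mbox{const}\cdot(\omega\cdot\beta).
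\]
The coefficients grow at most exponentially. We substitute
\[
a=t\,s^\omega c,\qquad\mbox{that is,}\quad a_v=t\,s^{\omega_v}c_v .
\]
For $|t|\leq1$, for $c$ in a compact subset of $(\C^*)^V$ and for small $s$, the series converge, and $\Phi_0=1+O(s)$, $\Phi_v=O(s)$. Hence $c'_v=c_v\exp(\Phi_v/\Phi_0)$ may be used as coordinates in place of the $c_v$. In these coordinates,
\[
\ell_\theta=\rho_\theta\cdot\log c' .
\]
Let $a^\theta\in\C^V$ have entries $1$ on $\theta$ and $0$ elsewhere. Using $m_\theta$, the same estimate shows that $\Phi_0$ and $\ell_\theta$ are holomorphic near $a^\theta$. Where $a$ is supported on $\theta$, they reduce to $1$ and $\log a^{\rho_\theta}$.

For a Calabi--Yau threefold with Gromov--Witten invariants $N_\beta$ of genus zero, let $\CF(\tau)=\tau^3/6+\sum_{\beta\neq0}N_\beta e^{\beta\cdot\tau}$ be the potential on $H^2$. The components of its $J$-function span the space
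\[
\CJ=\big\langle\,1,\ \mbox{linear forms in }\tau,\ \partial_E\CF\ \ (E\in H^2),\ (\partial_\tau-2)\CF\,\big\rangle ,
\]
where $\partial_\tau$ is the Euler field. By a {\em component} of $I$ we mean a function $\int_{\hX}\alpha\, I$ with $\alpha$ ambient. By the Hodge index theorem, the intersection pairing on ambient classes has rank $2h+2$. The leading term $a^D$ then shows that the components form a space of dimension $2h+2$.

{\bf Theorem:} (cf.\ \cite{Gi}, \cite[Theorem 25]{CCIT}, \cite[Proposition 2.4, Theorem 5.7]{Ir})
{\em
\begin{itemize}
\item[(i)] $I/\Phi_0$ is the $J$-function of $\hX$ at $\tau$. In the favourable case the components of $I$ therefore form the space $\Phi_0\cdot\CJ(\hX)$.
\item[(ii)] Every component of $I$ is a period of $Y_a$.
\end{itemize}
}

For (ii), Iritani identifies the period of the positive real locus of $Y_a$ with the component given by the Gamma class. Monodromy in the $a_v$ yields all the others. If $V$ generates only a sublattice of $N$, one applies his theorem to that sublattice. The components of $I$ stay the same, and the real cycle lifts along the isogeny of tori.

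\no{3.2}
{\bf For the rest of the paper, $\hX$ is favourable or $r=1$.}

We define a subspace $W\subseteq H_3(Y,\C)$. For $r\geq2$ it is zero. For $r=1$, let $G$ be a two-dimensional face of $\Delta$ with $g_G$ interior lattice points, and let $\mu_0,\dots,\mu_{l_G}$ be the lattice points of the dual edge. The polynomial $f_G=\sum_{v\in G}a_vx^v$ defines a curve $C_G$ of genus $g_G$ in a two-dimensional torus. For $0<j<l_G$, the divisor $E_j\subseteq Y$ belonging to $\mu_j$ contains $C_G\times\PP^1$, and the fibres form a chain of $(-2)$-curves transversal to $C_G$. Choose $2g_G$ cycles $\gamma$ on $C_G$ which give a basis of $H_1(\overline{C_G})$. Let $W$ be spanned by the cycles $\gamma\times\PP^1\subseteq E_j$ for all $G$ and $j$.

For each $G$, their intersection matrix is, up to sign, the tensor product of a Cartan matrix with that of $\overline{C_G}$. Cycles for different $G$ are disjoint. Thus $W\cap W^\bot=0$ and $\dim W=2\sum_Gg_G(l_G-1)$. Batyrev's formula \cite{Ba1} reads $h^{1,1}(\hX)=h+\sum_Gg_G(l_G-1)$. So in all cases
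\[
b_3(Y)=2h+2+\dim W .
\]

{\bf Lemma:}
{\em
\begin{itemize}
\item[(1)] The period of a class vanishes identically if and only if the class lies in $W$. Every period is a component of $I$.
\item[(2)] Let $u$ be a period such that, for $c$ in some open set, $u(s^\omega c)$ extends holomorphically to $s=0$ and vanishes there. Then $u=0$.
\end{itemize}
}

{\bf Proof:}
(1) The cycles in $W$ lie on surfaces, so their periods vanish. Now use Theorem (3.1)(ii) and count dimensions.

(2) The family $Y_a$ is smooth outside the zero set of some polynomial. At $a=s^\omega c$, write this polynomial as $s^n(q(c)+O(s))$ with $q\neq0$. Along any path in the connected set $\{q\neq0\}\subseteq(\C^*)^V$, the period $u$ continues to a single-valued function of small $s\neq0$. Its Laurent coefficients continue analytically. So the coefficient of $s^0$ remains zero.

We move $c$ into the domain of convergence of $I$. There $u=\int\alpha\,I$ by (1). The terms containing $\log s$ must cancel, and the coefficient of $s^0$ is
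\[
\sum_{\beta\in\Lambda_+,\ \omega\cdot\beta=0}c^\beta\int\alpha\,c^D\,\frac{A(\beta+D)}{A(D)}\,.
\]
Its vanishing forces that of the leading term $\int\alpha\,c^D$. Since the $D_v$ generate the ambient cohomology, $\alpha$ is orthogonal to all of it. Hence $u=0$. \qed

\no{3.3}
Let $p=(\theta,\sigma)\in\CP$. Depending on $|I(\theta)|$, the equations of $Y_{a^\theta}$ in the chart of $\sigma$ are
\[
z_1z_2=x^*(1+x_1)(1+x_2)\qquad\mbox{or}\qquad z_1z_2=x^*(1+x_1),\quad z_3z_4=x^*(1+x_1),
\]
together with $z_\mu=0$ for the remaining $\mu$. Here the $x_j$ are the coordinates on $O_\sigma$ given by edges of $\theta$, and $x^*$ stands for various monomials in them. Both systems have a node at the point $z=0$, $x_j=-1$.

For $a$ near $a^\theta$ we eliminate the remaining $z_\mu$, and in the second case also $x_1$. Then we apply the equivariant Morse lemma with parameters. We obtain a small neighbourhood $B_p$ of this point in which $Y_a$ has the form
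\[
\{y_1y_2-y_3y_4=\delta_p(a)\}\,/\,K_\sigma
\]
with $\delta_p$ holomorphic near $a^\theta$. For $\delta_p\neq0$ this is smooth and contains the vanishing cycle $S_p=S^3/K_\sigma$, a lens space. For $\delta_p=0$ it has one singular point, a {\em hyperconifold of order $m_p$}. This is the toric singularity over a parallelogram of area $m_p$ with primitive edges. For $m_p=1$ it is a node. Rescaling the $y_j$ by $\sqrt{\delta_p}$ shows that $\int_{S_p}\Omega_a$ equals $\delta_p$ times a holomorphic unit.

{\bf Proposition:}
{\em
Near $a^\theta$ we have $\int_{S_p}\Omega_a=\kappa_p\,\Phi_0\,\ell_\theta$ with a constant $\kappa_p\neq0$. In particular, $Y_a$ is singular in $B_p$ if and only if $\ell_\theta(a)=0$.
}

{\bf Proof:}
First let $a$ be supported on $\theta$. The two edges of $\theta$ in the direction of $x_1$ give binomials with roots $\xi,\xi'$ near $-1$, and $\xi/\xi'=a^{\pm\rho_\theta}$.

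In the second case, the sphere is the family of tori $|z_1|=|z_2|$, $|z_3|=|z_4|$ over the segment $[\xi,\xi']$. The form $\Omega_a$ is a constant multiple of $\dlog z_1\wedge\dlog z_3\wedge\dlog x_1$. So the period is a non-zero constant times $\log(\xi/\xi')$.

In the first case, $\Omega_a=\pm\dlog z_1\wedge\dlog x_1\wedge\dlog x_2$. The sphere is the family of circles $|z_1|=|z_2|$ over a disc in the $(x_1,x_2)$-torus. The boundary of the disc lies on the curve $x_2=\mbox{const}\cdot(x_1-\xi)/(x_1-\xi')$, over a loop enclosing $\xi$ and $\xi'$. So the period is
\[
\pm2\pi i\oint\log x_2\,\dlog x_1=\pm(2\pi i)^2\log(\xi/\xi').
\]

This determines $\kappa_p$. The function $\Phi_0\ell_\theta$ is an analytic continuation of a component of $I$. Hence $u=\int_{S_p}\Omega_a-\kappa_p\Phi_0\ell_\theta$ is a period. It is holomorphic near $a^\theta$ and vanishes where $a$ is supported on $\theta$. Periods are invariant under translations of the torus. Translation by $s^{m_\theta}$ turns $s^\omega c$ into a vector with entries $c_v$ on $\theta$ and $O(s)$ elsewhere. So Lemma (3.2)(2) applies for $c$ near $(1,\dots,1)$, and $u=0$. \qed

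\section{The mirror theorem}

\no{4.1}
We place all the local models in one threefold. Let $a=t\,s^\omega c$ with $0<|t|\leq1$, with $0<|s|<s_0$, and with $\log c$ in a small ball $B$ around $0$. For $p=(\theta,\sigma)$, let $b_\sigma\in\frac12M$ be the sum of the barycentres of $\sigma_1,\dots,\sigma_r$. Then $b_\sigma\geq-1$ on $V$, with equality on $\theta$. Hence the substitution
\[
x=\lambda_p\,x',\qquad\lambda_p=t^{b_\sigma}s^{m_\theta},
\]
changes $a$ into a vector with entries $c_v$ on $\theta$ and $O(s)$ elsewhere. So (3.3) describes $Y_a$ inside $\lambda_pB_p$.

{\bf Proposition:}
{\em
Let $s_0$ and $B$ be small enough. If $t\neq0$ is sufficiently small, locally uniformly in $(s,c)$, then the sets $\lambda_pB_p$ are disjoint and $Y_a$ is a smooth threefold outside them.
}

The proof is given in \S 5. Let $\CU\subseteq(\C^*)^V$ be the open set of these $a$, and put
\[
Z=\{a\in\CU\mid\ell_\theta(a)=0\mbox{ for all }\theta\in\Theta\}.
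\]
In the coordinates $\log c'$ these equations are linear. Since $c'=c+O(s)$, the set $Z$ is a non-empty manifold whose codimension is the rank of the $\rho_\theta$, $\theta\in\Theta$. By Proposition (3.3), $Z$ consists of those $a\in\CU$ for which $Y_a$ has exactly $|\CP|$ singular points. This is a constructible condition. Thus $Z$ is the intersection of $\CU$ with an {\em algebraic} subvariety.

\no{4.2}
We need the following variant of the usual criterion for projective small resolutions.

{\bf Lemma:}
{\em
Let $a\in\CU$, and let $\CP'\subseteq\CP$ index the singular points of $Y_a$. Put $k'=\sum_{p\in\CP'}m_p$, and let $e'$ be the rank of the $S_p$, $p\in\CP'$, in $H_3(Y,\Q)$. Then $Y_a$ has a projective crepant resolution if and only if each of these $S_p$ with $m_p=1$ is a linear combination of the others. Such a resolution is a Calabi--Yau threefold with
\[
h^{1,1}=h^{1,1}(Y)+k'-e',\qquad h^{2,1}=h^{2,1}(Y)-e'.
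\]
}

{\bf Proof:}
The parallelogram of a hyperconifold of order $m\geq2$ has $m-1$ interior lattice points. Successive star subdivisions at these points give a crepant resolution with a relatively ample exceptional divisor. So these points can be resolved by a projective morphism $Y_1\to Y_a$. Let $\widetilde Y\to Y_1$ be an analytic small resolution of the remaining nodes. The fibre of $\widetilde Y$ over the point $p$ has Euler number $2m_p$, contains $m_p-1$ surfaces, and has no odd rational homology.

Let $U$ be the smooth locus of $Y_a$. It is homeomorphic to the complement of the $S_p$ in a nearby smooth fibre $Y$. The $S_p$ are rational homology spheres. With rational coefficients, this gives $H^1(U)=0$ and the exact sequences
\[
0\to H^2(Y)\to H^2(U)\to\Q^{\CP'}\to H^3(Y),\qquad
0\to\Q^{\sum(m_p-1)}\to H^2(\widetilde Y)\to H^2(U)\to0 .
\]
The last map of the first sequence is given by the classes $S_p$. Hence $b_1(\widetilde Y)=0$ and $b_2(\widetilde Y)=b_2(Y)+k'-e'$. The Euler number of $\widetilde Y$ exceeds that of $Y$ by $2k'$, so $b_3(\widetilde Y)=b_3(Y)-2e'$. As $\widetilde Y$ is Moishezon with trivial canonical class and $b_1=0$, we have $H^1(\mathcal O)=H^2(\mathcal O)=0$. This yields the Hodge numbers, which are the same for all projective crepant resolutions.

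At a node, the corresponding coordinate of $H^2(U)\to\Q^{\CP'}$ is, up to sign, the degree on the exceptional curve. So an ample class gives a relation involving every node. Conversely, such a relation gives a line bundle on $\widetilde Y$ with non-zero degree on each of these curves. After flopping the curves of negative degree, it is ample over $Y_1$. \qed

\no{4.3}
Next we compare the relations on the two sides.

{\bf Proposition:}
{\em
The $S_p$, $p\in\CP$, span a space of dimension $e$. The threefold $X_0$ is smoothable if and only if each $S_p$ with $m_p=1$ is a linear combination of the others.
}

{\bf Proof:}
Suppose that $\hX$ is favourable. Then the exceptional curves satisfy the same relations as their vectors $\rho_\theta$. By Proposition (3.3) and Lemma (3.2)(1), so do the classes $S_p/\kappa_p$. By Lemma (2.3), the same squares occur on both sides. That lemma also shows that both conditions fail in the same case, namely when some $\rho_\theta$ with $k_\theta=1$ is not in the span of the other $\rho_{\theta'}$, $\theta'\in\Theta$.

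Now let $r=1$, and use the notation of (3.2). A square $\theta\subseteq G$ has $k_\theta=l_G$. By \cite{Ba1}, $H^2(\hX,\Q)$ is spanned by the components of the toric divisors. Such a divisor can be reducible only if $v$ is interior to some $G$. It then has $l_G$ components, one over each point in which the hypersurface meets the orbit of $G$. Index the exceptional curves over $\theta$ by these points, $j=1,\dots,l_G$. Then rational numbers $\nu_{\theta,j}$ form a relation among the curves if and only if
\begin{itemize}
\item[(a)] $\sum_{\theta,j}\nu_{\theta,j}\,\rho_\theta=0$, and
\item[(b)] for every interior point $v$ of every $G$, the sum $\sum_{\theta\subseteq G}\nu_{\theta,j}\,\rho_{\theta,v}$ does not depend on $j$.
\end{itemize}
The $\theta$-cones are the cones $\langle\mu_{j-1},\mu_j\rangle$. We show that their cycles $S_{\theta,j}$ have the same relations. Orient them such that $\kappa_p=(2\pi i)^2$. Then (a) says that $\sum\nu_{\theta,j}S_{\theta,j}$ lies in $W$. It remains to see that (b) says that it lies in $W^\bot$.

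To compute the local intersection numbers, we may set the coefficients outside $G$ to zero. The local equation becomes $z_1z_2=f_G$. The sphere $S_{\theta,j}$ is a family of circles over a disc bounded by a loop $\gamma_\theta\subseteq C_G$. The circles are orbits of the one-parameter group $\mu_j-\mu_{j-1}$, which does not depend on $j$. The sphere meets $z_1=0$ and $z_2=0$ transversally in $\gamma_\theta$, with opposite orientations. So its intersection number with $\gamma\times\PP^1\subseteq E_i$ is $(\delta_{i,j}-\delta_{i,j-1})\,\gamma_\theta\cdot\gamma$, up to a sign depending only on $G$. Orthogonality to $W$ thus means that $\sum_\theta\nu_{\theta,j}\gamma_\theta\in H_1(\overline{C_G},\Q)$ does not depend on $j$.

For $a$ supported on $G$ we have $\Phi_0=1$, so the integral of $\dlog x_1\wedge\dlog x_2$ over the disc is $2\pi i\,\ell_\theta$. Its derivatives with respect to the interior coefficients $a_v$ are, up to sign, the integrals over $\gamma_\theta$ of the standard basis of holomorphic $1$-forms on $\overline{C_G}$. Hence a rational combination $\sum\nu_\theta\gamma_\theta$ vanishes if and only if $\sum\nu_\theta\ell_\theta$ does not depend on these $a_v$. For $w\in\partial G$, the series $\Phi_w$ does not involve them. So this happens if and only if $\sum\nu_\theta\rho_\theta$ vanishes at the interior points of $G$. This gives (b). \qed

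\no{4.4}
Theorem (2.1), Lemmas (2.3) and (4.2), Proposition (4.3) and the duality $h^{p,q}(Y)=h^{3-p,q}(\hX)$ now give the first part of our result.

{\bf Theorem:}
{\em
Let $\hX$ be a hypersurface or favourable, and let $a\in Z$. The singularities of $Y_a$ are hyperconifolds whose orders add up to the number $k$ of nodes of $X_0$. For a hypersurface they are $k$ nodes. The threefold $X_0$ has a smoothing $X$ if and only if $Y_a$ has a projective crepant resolution $X^*_a$, and then
\[
h^{1,1}(X^*_a)=h^{2,1}(X),\qquad h^{2,1}(X^*_a)=h^{1,1}(X).
\]
}

\no{4.5}
We turn to Gromov--Witten invariants. The space $H^2(X,\C)$, with its cubic form, is the subspace of $H^2(\hX,\C)$ orthogonal to the exceptional curves. By Li and Ruan \cite{LR}, see also \cite[\S 3]{IX}, every class $b\neq0$ on $X$ satisfies
\[
N_b(X)=\sum_{\beta\mapsto b}N_\beta(\hX),
\]
and only finitely many terms are non-zero. An exceptional curve contributes $1/n^3$ in degree $n$.

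{\bf Theorem:}
{\em
Let $\hX$ be favourable, and let $X$ be a smoothing of $X_0$. Then each branch of $\tau$ is a submersion from $Z$ to $H^2(X,\C)$. For $s_0$ small, the periods of $\Omega_a/\Phi_0$ on $X^*_a$ form the space $\CJ(X)$, evaluated at $\tau(a)$. In particular, the family $X^*_a$ contains all small deformations of its members.
}

{\bf Proof:}
The first claim is clear in the coordinates $\log c'$. We write the potential of $\hX$ as
\[
\CF=\frac{\tau^3}6+\sum_{\theta\in\Theta}k_\theta\operatorname{Li}_3(e^{\ell_\theta})+\CF_+\,,\qquad
\CF_+=\sum_{\omega\cdot\beta>0}N_\beta\,e^{\beta\cdot\tau}.
\]

{\em Convergence.} Put $t=1$. By the finiteness above, $\CF_+=\sum_{n>0}s^nF_n(c')$ with Laurent polynomials $F_n$. By Theorem (3.1), the series $\sum n\,s^nF_n(c')$ equals a period divided by $\Phi_0$, minus $\omega\tau^2/2$. We continue this function along paths in $\{q\neq0\}$, as in (3.2). Its Laurent coefficients in $s$ remain the $nF_n$. So the series converges near $\{s=0\}\times\{q\neq0\}$. By the maximum principle, applied to small discs whose boundaries avoid $\{q=0\}$, it converges near all of $\{s=0\}\times(\C^*)^V$. Cauchy's estimates now give absolute convergence for $|t|\leq1$, for $c'$ in any compact set, and for small $s$.

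{\em Continuation to $Z$.} Choose an ample class $\chi\in\R^V$ on $\hP$, and follow the path $c'=\exp(-\lambda\chi)$ from $\lambda\gg0$ to $\lambda=0$. Along it, all $\ell_\theta$ are negative until the end. By Theorem (3.1) and Lemma (3.2)(1), the periods near a point $a\in Z$ therefore form the space $\Phi_0\cdot\CJ(\hX)$, computed from the above formula with the principal branch of $\operatorname{Li}_3$. For this branch,
\[
\operatorname{Li}_3(e^\ell)=-\tfrac12\,\ell^2\log(-\ell)+(\mbox{a holomorphic function with value }\zeta(3)\mbox{ at }0).
\]
Hence $(\partial_\tau-2)\CF$ is holomorphic at $a$. The logarithmic part of $\partial_E\CF$ is $-\sum_\theta k_\theta(E\cdot\rho_\theta)\,\ell_\theta\log(-\ell_\theta)$. No two $\rho_\theta$ are proportional, so $\partial_E\CF$ is holomorphic exactly for $E\in H^2(X)$. Thus the periods which are holomorphic at $a$ form a subspace of codimension $e$.

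{\em Restriction to $Z$.} Let $U$ be the smooth locus of $Y_a$. Cycles in $U$ move to all nearby fibres, so their periods are holomorphic at $a$. Their classes fill out the orthogonal complement of the $S_p$ in $H_3(Y)$, which has codimension $e$ as well. Hence they give all the holomorphic periods. Moreover, $H_3(U)\to H_3(X^*_a)$ is onto, since the exceptional set has no odd cohomology.

So the normalized periods of $X^*_a$ are spanned by the restrictions to $Z$ of $1$, of the linear forms, of the $\partial_E\CF$ with $E\in H^2(X)$, and of $(\partial_\tau-2)\CF$. By the formula of Li and Ruan, $\CF$ restricts on $H^2(X)$ to the potential of $X$ plus the constant $k\,\zeta(3)$. We obtain $\CJ(X)$. Finally, these periods include $h^{1,1}(X)=h^{2,1}(X^*_a)$ functions with independent differentials. So the Kodaira--Spencer map is onto. \qed

{\bf Corollary:}
{\em
Each of the $30241$ smoothings in \cite{BK} has an algebraic family of smooth projective mirrors in the sense of Theorems (4.4) and (4.5). For the $210$ of them with Picard number one, the Picard--Fuchs equation of this family has order four.
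}

\section{The proof of Proposition (4.1)}

We let $t$ tend to zero first. This forces singular points towards singular zeros of the polynomials of two-dimensional faces. The parameter $s$ then forces them towards the squares.

\no{5.1}
{\em Singular zeros on faces:}
The following is a standard argument from patchworking.

{\bf Lemma:}
{\em
Let $G$ be a face of $\Delta$ of dimension at most two, let $\log c\in B$, and let $s$ be small. Suppose that, for some point $x$ of the torus, the numbers $u_v=s^{\omega_v}c_vx^v$, $v\in G\cap V$, satisfy $\sum u_v\,v=0$. Then $G$ contains a square $\theta$ such that $[u]$ is close to $[\rho_\theta]$ in projective space. The distance tends to zero with $s$, uniformly in $c$ and $x$.
}

{\bf Proof:}
Take a sequence of such data with $s\to0$. Normalize $u$ by $\max|u_v|=1$ and pass to a limit $\bar u\neq0$. The numbers $\log|u_v|/\log|s|$ are non-negative, and they tend to zero on the support of $\bar u$. Up to $o(1)$, they differ from $\omega_v$ by an affine function on $G$.

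Suppose that this support is not contained in a cell. By strict convexity, its barycentre is then a convex combination of points of $G\cap V$ with a strictly smaller mean value of $\omega$. This is a contradiction. So $\bar u$ is a non-zero relation among the vertices of a cell. The cell is a square $\theta$, and $\bar u$ is a multiple of $\rho_\theta$. \qed

\no{5.2}
{\em The limit of singular points:}
Take a sequence of parameters with $t\neq0$ converging to $(0,s,c)$, where $s\neq0$. Suppose that we are given singular points $y_n$ on the corresponding $Y_a$. We have to show that a subsequence lies in one of the $\lambda_pB_p$.

We may assume that the $y_n$ converge to a point $y$ of some orbit $O_\sigma$, and we lift them to $\C^{\dim\sigma}\times O_\sigma$. The equations are
\[
w_i=t\,g_i\,,\qquad g_i=w_i\sum_{v\in V_i}s^{\omega_v}c_vx^v .
\]
Since $w_i(y)=0$, all $\sigma_i$ are non-empty. We have
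\[
\dim O_\sigma=3-\textstyle\sum_i(|\sigma_i|-1).
\]
The restriction of $g_i$ to $O_\sigma$ consists of the terms belonging to
\[
F_i=\{v\in V_i\mid\langle\mu,v\rangle=-\delta_{ij}\mbox{ for all }j\mbox{ and }\mu\in\sigma_j\}.
\]
This set is non-empty because $\psi_i$ is linear and non-zero on $\sigma$, and it is parallel to $\sigma^\bot$. The union of all $F_i$ is cut out of $V$ by the face $\Delta\cap\{b_\sigma=-1\}$, where $b_\sigma$ is again the sum of the barycentres. The $\varphi_j$ are affine and non-negative on this face. So any union of some of the $F_i$ is also cut out by a face.

Put $J=\{i\mid|\sigma_i|\geq2,\ g_i(y)=0\}$. If $J\neq\emptyset$, then $\dim O_\sigma\geq1$, and therefore $\sum_i(|\sigma_i|-1)\leq2$.

{\bf Claim:}
{\em
After passing to a subsequence, there is a vector $0\neq\eta\in\C^r$ supported on $J$ such that $\sum\eta_i\,d(g_i|_{O_\sigma})$ vanishes at $y$. Whenever $\eta_i\neq0$ and $|\sigma_i|=2$, both coordinates $z_\mu(y_n)$, $\mu\in\sigma_i$, are $O(t)$.
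}

{\bf Proof:}
At $y_n$, either the differentials of the equations are dependent, or $K_\sigma$ has a non-trivial stabilizer.

In the first case, write $\sum_j\eta^{(n)}_j\,d(w_j-tg_j)=0$ with unit vectors $\eta^{(n)}$ converging to $\eta$. The components along $O_\sigma$, divided by $t$, give the required vanishing in the limit. The component of $dz_\mu$, for $\mu\in\sigma_i$, reads
\[
\eta^{(n)}_i\,\frac{\partial w_i}{\partial z_\mu}=t\sum_j\eta^{(n)}_j\,\frac{\partial g_j}{\partial z_\mu}\,.
\]
For $|\sigma_i|=1$ this shows $\eta_i=0$. For $|\sigma_i|=2$ and $\eta_i\neq0$ it gives the estimate. Multiplying by $z_\mu$, substituting $w_i=tg_i$ and dividing by $t$, we obtain $\eta_i\,g_i(y)=0$. So $\eta$ is supported on $J$.

In the second case, an element of the stabilizer can move $z_\mu$, $\mu\in\sigma_i$, only if $z_\mu(y_n)=0$ and $|\sigma_i|\geq2$. Then $g_i(y_n)=0$, so $i\in J$ for large $n$. At least four coordinates are moved. Hence $J$ has two elements, $O_\sigma$ is a curve, and all four coordinates vanish at $y_n$. On a curve any two differentials are dependent. \qed

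\no{5.3}
{\em Locating the points:}
The sets $F_i$ with $\eta_i\neq0$ span a face $G$ of $\Delta$ of dimension at most two. Indeed, either there is one such set and $\dim O_\sigma\leq2$, or there are two and both are parallel to the line $\sigma^\bot$.

For $v\in F_i\subseteq G$, let $u_v$ be $\eta_i$ times the value at $y$ of the corresponding term of $g_i$. These numbers have the form required in Lemma (5.1). The equations $g_i(y)=0$ and the Claim say that $\sum u_v\,v=0$. So we obtain a square $\theta\subseteq G$. In particular $\dim G=2$. The formula for $\dim O_\sigma$ now shows that $\sigma$ is a $\theta$-cone and that $I(\theta)$ is the support of $\eta$. Put $p=(\theta,\sigma)$.

Translating by $s^{m_\theta}$, we may assume that $\omega$ vanishes on $\theta$ and is positive elsewhere. Since $[u]$ is close to $[\rho_\theta]$ and $c$ is close to $1$, the coordinates $x_j(y)$ are close to $-1$. The remaining factor $t^{b_\sigma}$ of $\lambda_p$ replaces $z_\mu$ by $z'_\mu=t^{-1/|\sigma_i|}z_\mu$ for $\mu\in\sigma_i$.

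If $i\in I(\theta)$, the Claim gives $z'_\mu(y_n)\to0$. Otherwise $z'_\mu(y_n)=g_i(y_n)$ tends to $g_i(y)$. This is $O(s)$, because $\omega>0$ on $V_i$. Thus, for $s_0$ and $B$ small, $y_n$ lies in $\lambda_pB_p$ for large $n$.

It remains to check disjointness. As $t\to0$, the set $\lambda_pB_p$ shrinks towards a compact subset of $O_\sigma$. So different cones give disjoint sets. For a fixed $\sigma$, the terms of $\theta$ dominate all other terms of the $g_i$, $i\in I(\theta)$, on this subset. So different squares give disjoint sets, too. \qed

\section{Applications to toric degenerations}

\no{6.1}
In this section $\Sigma$ is the face fan of $\Delta$, and all $L_i$ are ample. So $V$ is the set of vertices, $\hX$ is favourable, and $\Theta$ contains every square. We compare $Z$ with the family proposed in \cite{Gr,Ba2,BK},
\[
Z_{\rm bin}=\{a\in\CU\mid a^{\rho_\theta}=1\mbox{ for all }\theta\}.
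\]

{\bf Definition:}
A square $\theta$ is {\em split} if there are an $m\in M$ with $m\geq-1$ on $\Delta$ and a decomposition of the face $F=\Delta\cap\{m=-1\}$ into lattice polytopes, $F=F'+F''$, such that
\begin{itemize}
\item[(i)] $\theta$ is the sum of an edge of $F'$ and an edge of $F''$, and
\item[(ii)] every sum of a vertex of $F'$ and a vertex of $F''$ is a vertex of $F$.
\end{itemize}
For instance, $\theta$ is split if $F=\theta$ for some $m$.

{\bf Lemma:}
{\em
Let $P$ be terminal. If some first order deformation of $P$ is non-trivial at the generic point of $O_\theta$, then $\theta$ is split.
}

{\bf Proof:}
We may assume that the deformation is homogeneous of some degree $m\in M$. We use \cite[(6.6), (6.2), (3.4)]{AvS} for the chart of a facet $H\supseteq\theta$. Its $T^1$ vanishes in degree $m$ unless $m\geq-1$ on $H$. In that case it is the space of Minkowski weights on the edges of $H\cap\{m=-1\}$, modulo constants. Localization corresponds to restricting the weights.

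Hence $m=-1$ on $\theta$, and $m\geq-1$ on all facets containing $\theta$. By convexity, $m\geq-1$ on $\Delta$. The face $F$ then carries a Minkowski weight with different values on the two directions of $\theta$.

On triangles and squares, the conditions for a Minkowski weight only say that certain edges have equal weights. So the indicator function of the edges on which our weight takes one of these two values is again a Minkowski weight. Together with its complement it defines $F=F'+F''$ satisfying (i). Condition (ii) holds because all lattice points of $F$ are vertices. \qed

\no{6.2}
For a split square the correction term in $\ell_\theta$ cancels.

{\bf Proposition:}
{\em
Let $\theta$ be split by $F$. If $a\in\CU$ satisfies $a^{\rho_{\theta'}}=1$ for all squares $\theta'\subseteq F$, then $\sum_v\rho_{\theta,v}\Phi_v(a)=0$.
}

{\bf Proof:}
We first show that $f=\sum_{w\in F\cap V}a_wx^w$ factors. Each edge of $F$ is primitive, so it comes either from $F'$ or from $F''$. The function $\log a$ on the vertices is affine on every two-dimensional face. Keep its differences along the edges of the first kind, and replace them by zero along the others. The resulting cochain is closed on all triangles and squares.

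Hence $\log a=\alpha'+\alpha''$, where $\alpha'$ is constant along edges of the second kind and $\alpha''$ along edges of the first kind. For fixed $v'$, the normal cones of the vertices $v'+v''$ subdivide the normal cone of $v'$. So these vertices are connected by edges of the second kind, and $\alpha'$ depends only on $v'$. Likewise $\alpha''$ depends only on $v''$. By (ii), $f=f'f''$ with Newton polytopes $F'$ and $F''$.

For a vertex $v$, let $\log_vf$ be the expansion of $\log(f/a_vx^v)$ in the cone of $F$ at $v$. Then $\log_{v'+v''}f=\log_{v'}f'+\log_{v''}f''$. So (i) gives
\[
\sum_{v\in\theta}\rho_{\theta,v}\,\log_vf=0 .
\]

Now consider those terms of $\sum\rho_{\theta,v}\Phi_v$ for which the entries $\beta_w\geq0$, $w\notin F$, are fixed. Then $\sum_{w\in F}\beta_ww$ is fixed, and so is
\[
n=\sum_{w\in F}\beta_w=\sum_{w\notin F}\beta_w\langle m,w\rangle\geq0 .
\]
The $\varphi_i$ are linear on the cone over $F$. So the numerator of $A(\beta)$ is the same for all these terms, and its derivative in the direction $\rho_\theta$ vanishes. It remains to treat $R(\beta)=\prod_{w\in F\cap V}\Gamma(1+\beta_w)^{-1}$. Expand $(a_vx^v)^n(f/a_vx^v)^{n+\varepsilon}/\Gamma(1+n+\varepsilon)$ by the binomial theorem and differentiate at $\varepsilon=0$. This gives
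\[
\sum_{\sum\beta_w=n}\frac{\partial R}{\partial\beta_v}(\beta)\;a^\beta x^{\sum\beta_ww}
=\frac{f^n}{n!}\Big(\log_vf-\frac{\Gamma'(1+n)}{\Gamma(1+n)}\Big),
\]
with $\beta$ running through $\Z^{F\cap V}$. Since $f^n$ is a Laurent polynomial, the alternating sum of the right hand sides over $v\in\theta$ is zero. \qed

{\bf Theorem:}
{\em
Suppose that the vectors $\rho_\theta$ of the split squares span those of all squares. Then $Z=Z_{\rm bin}$ for small $s_0$. In particular, this holds if $P$ is terminal and has a one-parameter deformation whose total space is smooth at the generic point of each $O_\theta$.
}

{\bf Proof:}
By the proposition and linearity, all the functions $\sum_v\rho_{\theta,v}\Phi_v/\Phi_0$ vanish on the linear subspace of $B$ on which all $\rho_\theta\cdot\log c$ vanish. Their derivatives are $O(s)$. So away from this subspace they cannot cancel the vector $(\rho_\theta\cdot\log c)_\theta$. The last claim follows from Lemma (6.1). \qed

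Together with Theorem (4.4), this answers Batyrev's problem on Hodge numbers \cite[\S 4]{Ba2} for threefolds cut out by ample divisors in such degenerations.

{\bf Example:}
For the degeneration of the Grassmannian in \cite{Gr}, the vertices of $\Delta$ are the arrows of a rectangular grid, with one additional arrow at each of two opposite corners. An arrow stands for the vector ``head minus tail''. The squares are the boxes of the grid. For a box, let $m$ be $+1$ at its initial corner, $-1$ at its final corner, and $0$ elsewhere. Then $m=-1$ on the four arrows of the box and $m\geq0$ on all others. So every square is split. The family of \cite[Conjecture 6.1.2]{Gr} therefore has projective crepant resolutions with the conjectured Hodge numbers.

\no{6.3}
We end with a member of the list of \cite{BK} for which $Z_{\rm bin}$ is not a mirror family. Let $v=(\frac12,\frac12,\frac12)$ and $N=(\Z^3+\Z v)\oplus\Z$. Let $\Delta$ be the double pyramid over the cube $[-\frac12,\frac12]^3\times\{0\}$ with apexes $u=(0,1)$ and $u'=(v,-1)$. Its two-dimensional faces are unimodular triangles and the six squares of the cube. The polar polytope is
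\[
\nabla=\{(m,j)\mid |m_1|+|m_2|+|m_3|\leq2,\ -1\leq j\leq1+\langle m,v\rangle\},
\]
where the lattice requires $m_1+m_2+m_3$ to be even. So $\Delta$ is reflexive, with $k_\theta=1$ for the three squares containing $v$ and $k_\theta=3$ for the other three.

The polytope $\nabla$ has $57$ lattice points, two of them interior to facets. Hence $(h^{1,1},h^{2,1})(\hX)=(6,50)$. The six vectors $\rho_\theta$ have rank $4$, and each lies in the span of the others. Thus the $12$ nodes can be smoothed, and $X$ has Hodge numbers $(2,58)$.

The squares with $k_\theta=3$ are split with $F=\theta$, since their dual edges have interior lattice points. On the other hand, $u+u'=v$ is the only way to write a vertex as a sum of two vertices. So on $Z_{\rm bin}$ the three squares containing $v$ have
\[
\ell_\theta=\pm\,a_ua_{u'}/a_v+(\mbox{terms of higher degree})\neq0 .
\]
The general member of the proposed family therefore has $9$ nodes instead of $12$. Their vanishing cycles have rank $3$. By Lemma (4.2), its small resolutions have Hodge numbers $(56,3)$ instead of $(58,2)$. The local computation in \cite[\S 3]{BK} omits the monomials which are divisible by just one of the two transversal coordinates. Here these are $x^u$ and $x^{u'}$.

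In this example the true mirror has a closed form. Up to translations of the torus, it is
\[
(1-a_ux^u)(1-a_{u'}x^{u'})=b\,x^{-v}(1+x_1)(1+x_2)(1+x_3).
\]
Indeed, only the coefficient of $x^v$ has been changed, so the nine nodes remain. In the chart of the top square we have the coordinates $z_1=x^{-u}$, $z_2=x^{-u'}$, and the equation becomes
\[
(z_1-a_u)(z_2-a_{u'})=b\,(1+x_1^{-1})(1+x_2^{-1})(1+x_1x_2z_1^2z_2^2).
\]
This has a node at $z_1=a_u$, $z_2=a_{u'}$, $x_1=x_2=-1$. By symmetry, the other two missing nodes are present as well.

\end{document}
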